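\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\db}[1]{[\![#1]\!]}
\newcommand{\iso}{\cong}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corol}[equation]{Corollary}

\title{Group bases of Iwasawa algebras and the isomorphism problem for pro-$p$ groups}
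\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In 1987, Roggenkamp and Scott \cite{RS} solved the isomorphism problem for integral group rings of finite $p$-groups. They showed that the $p$-adic group ring already determines the group, and that it does so in the strongest possible sense:

\begin{theorem}[\cite{RS}, see also \cite{Weiss}]\label{thm RS}
Let $G$ be a finite $p$-group and let $\alpha:\Z_pH\to\Z_pG$ be an isomorphism of group rings that preserves the augmentation. Then $\alpha(H)$ is conjugate to $G$ by a unit of $\Z_pG$.
\end{theorem}

Both the class of groups and the ring of coefficients matter here. Hertweck \cite{Hertweck} found non-isomorphic finite groups with isomorphic integral group rings, and Garc\'ia-Lucas, Margolis and del R\'io \cite{GMR} found non-isomorphic finite $2$-groups with isomorphic group algebras over $\F_2$. We are concerned with the isomorphism problem for pro-$p$ groups: does the completed group algebra $\Z_p\db{G}$ determine $G$? When $G$ is $p$-adic analytic this ring is the Iwasawa algebra of $G$, whose structure has been studied intensively because of its role in number theory (see \cite{AB}). Weiss \cite{Weiss} extended Theorem \ref{thm RS} to all finite groups of units, and his result passes to completed group algebras (cf.\ \cite{Rog}), but it gives information only about finite subgroups. We know of no earlier solution of the problem for analytic groups.

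We extend Theorem \ref{thm RS} in two directions. A finitely generated pro-$p$ group has \emph{finite virtual first Betti number} if the dimension of $\Hom(U,\Q_p)$ is bounded as $U$ runs through its open subgroups, and it is \emph{FAb} if these spaces are all zero. Our main theorem solves the isomorphism problem for the first class of groups at every odd prime.

\begin{theorem}\label{main}
Let $p$ be an odd prime and let $G$ be a finitely generated pro-$p$ group with finite virtual first Betti number. If $H$ is a profinite group such that $\Z_p\db{H}\iso\Z_p\db{G}$ as topological rings, then $H\iso G$.

In particular, for odd $p$ every $p$-adic analytic pro-$p$ group is determined by its Iwasawa algebra.
\end{theorem}

No restriction is placed on torsion or on finite normal subgroups. The theorem also covers many groups that are not analytic, among them $C_p\wr\Z_p$ and all just infinite pro-$p$ groups. Its conclusion cannot be improved to conjugacy, as the automorphisms of $\Z_p\db{\Z_p}=\Z_p\db{T}$ show. For FAb groups we do obtain conjugacy, and at every prime.

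\begin{theorem}\label{thm FAb}
Let $p$ be any prime, let $G$ be a finitely generated FAb pro-$p$ group and let $\alpha:\Z_p\db{H}\to\Z_p\db{G}$ be an isomorphism of topological rings that preserves the augmentation. Then $\alpha(H)$ is conjugate to $G$ by a unit of $\Z_p\db{G}$.
\end{theorem}

This applies to the open pro-$p$ subgroups of $\mathrm{SL}_n(\Z_p)$, to the Nottingham group and to the Galois group of the $p$-class field tower of any number field. Both theorems have consequences for integral group rings of abstract groups (Corollary \ref{cor abstract}). We do not know whether Theorem \ref{main} holds for $p=2$, or for all finitely generated pro-$p$ groups.

Neither theorem is obtained by applying Theorem \ref{thm RS} to finite quotients, because the image of $H$ in the group ring of a finite quotient of $G$ can be infinite. We compare instead the gradings of the algebra by the finite quotients of $G$ and of $H$. A character of order $p$ gives an operator congruent to the identity modulo $\zeta-1$, where $\zeta$ is a primitive $p$th root of unity. For finite groups, such congruences are controlled by Weiss' theorem on monomial lattices \cite[Thm 3]{Weiss}. Our substitute is that the commutator of two such operators, one from $G$ and one from $H$, has a logarithm, which is a derivation. It follows that the two gradings can be made to agree modulo any normal subgroup that supports the derivations (Theorem \ref{thm homogeneous}). This proves Theorem \ref{thm FAb}, without using Theorem \ref{thm RS}. For Theorem \ref{main} we go on to reduce to a normal subgroup of class two, by means of Weiss' theorem on permutation lattices. The argument requires an algebraically closed residue field, so we use the version of that theorem due to MacQuarrie, Symonds and Zalesskii \cite{MSZ}, and we need a descent theorem to return to $\Z_p$ (Theorem \ref{thm descent}).

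\section{Notation, terminology and background}

\subsection{Algebras and group bases}

Throughout, $k$ is an algebraic closure of $\F_p$ and $R$ is its ring of Witt vectors. Unless we say otherwise, subgroups of profinite groups are closed, maps are continuous, and products of ideals and derived subgroups $N'$ are understood topologically.

For a profinite space $X=\varprojlim X_i$ we write $R\db{X}=\varprojlim R[X_i]$. This is a pseudocompact $R$-module \cite[\S 1]{Brumer}, \cite[Ch.\ IV]{Gabriel}. Homomorphisms of pseudocompact modules have closed image, and an inverse limit of non-empty cosets of closed submodules is non-empty. We refer to the latter fact as \emph{linear compactness}.

For an abelian pro-$p$ group $A$ put $A_R=R\,\widehat{\otimes}_{\Z_p}A$, an exact functor of $A$. As $R$ is the $p$-adic completion of a free $\Z_p$-module with a basis containing $1$, we may fix a $\Z_p$-linear map $r:R\to\Z_p$ with $r(1)=1$. It induces retractions $r:A_R\to A$ that are natural in $A$.

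We always denote by $G$ a finitely generated pro-$p$ group and by $\Lambda$ the algebra $R\db{G}$. The augmentation is $\varepsilon$, the augmentation ideal of a subgroup $N$ is $I(N)\subseteq R\db{N}$, and a unit is \emph{normalized} if it has augmentation $1$. The ring $\Lambda$ is local, the powers of its maximal ideal $\m$ tend to zero, and $g\mapsto g-1$ identifies $k\otimes G/\Phi(G)$ with $\m/(\m^2+p\Lambda)$.

\begin{defn}
A \emph{group basis} of $\Lambda$ is a pro-$p$ group $H$ of normalized units such that the natural map $R\db{H}\to\Lambda$ is an isomorphism. Given $N\trianglelefteq G$, we say that $H$ is \emph{$N$-homogeneous} if each $h\in H$ lies in $R\db{gN}$ for some $g\in G$, and \emph{$N$-homogeneous modulo $p^n$} if each $h$ lies in $R\db{gN}+p^n\Lambda$ for some $g\in G$. In either case the coset $gN$ is the \emph{degree} of $h$.
\end{defn}

Group bases are finitely generated, since $\m/(\m^2+p\Lambda)$ has finite dimension. The degree is a continuous homomorphism $H\to G/N$, being a restriction of the map $\Lambda\to k\db{G/N}$.

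\begin{lemma}\label{lem degree}
If $H$ is an $N$-homogeneous group basis then $\deg:H\to G/N$ is onto and its kernel $M$ satisfies $R\db{M}=R\db{N}$. If $N$ is open then $R\db{\deg^{-1}(\gamma)}=R\db{\gamma}$ for every $\gamma\in G/N$.
\end{lemma}

\begin{proof}
For open $N$, the algebra is the direct sum both of the $R\db{\gamma}$ and of their submodules $R\db{\deg^{-1}(\gamma)}$, so these coincide. For general $N$, intersect over the open normal subgroups containing $N$.
\end{proof}

If $\alpha:\Z_p\db{H}\to\Z_p\db{G}$ is any isomorphism, then so is the map given by $h\mapsto\varepsilon(\alpha(h))^{-1}\alpha(h)$. The normalized units of $\Z_p\db{G}$ form a pro-$p$ group. Thus in Theorems \ref{main} and \ref{thm FAb} we may suppose that $H$ is a group basis of $\Lambda$ contained in $\Z_p\db{G}$.

\subsection{Permutation modules}

The following theorem is due to Weiss \cite{Weiss} over $\Z_p$. We need it over $R$.

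\begin{theorem}[{\cite[Thm 1.2]{MSZ}}]\label{thm Weiss}
Let $F$ be a finite $p$-group with a normal subgroup $E$ and let $U$ be an $RF$-lattice. If $U$ is free over $RE$ and $U^E$ is a permutation $RF$-module, then $U$ is a permutation $RF$-module.
\end{theorem}

As in \cite{Weiss}, it gives a conjugacy statement.

\begin{corol}\label{cor Weiss}
Let $M$ be a pro-$p$ group and let $P$ be a pro-$p$ group of normalized units of $R\db{M}$ whose image in $R[M/V]$ is finite for every open $V\trianglelefteq M$. Then $v^{-1}Pv\leqslant M$ for some unit $v$ of $R\db{M}$.
\end{corol}

\begin{proof}
Put $E=M/V$ and let $P_V$ be the image of $P$ in $RE$. Let $P_V\times E$ act on $RE$ by $(x,y)a=xay^{-1}$. This lattice is free of rank one over $E$ and its $E$-fixed points form a trivial module, so it has a permutation basis. The group $E$ acts regularly on this basis, so any basis element $v$ is a unit, and $xv=v\varphi(x)$ for a homomorphism $\varphi:P_V\to E$. After scaling, $\varepsilon(v)=1$. For each $V$ there are finitely many such $\varphi$, so they may be chosen compatibly. The units $v$ may then be chosen compatibly, by linear compactness.
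\end{proof}

For results of the following kind see \cite{Ardakov} and \cite{MS}.

\begin{lemma}\label{lem orbit sums}
If a pro-$p$ group $P$ acts on a profinite space $X$, then $R\db{X}^P$ is the closed span of the sums of the finite orbits.
\end{lemma}

\begin{proof}
Write $X$ as the inverse limit of finite quotient $P$-sets $X_i$. Fix $\mu\in R\db{X}^P$, one such quotient $X_0$ and an orbit $O\subseteq X_0$. Let $a$ be the coefficient of the sum of $O$ in the image of $\mu$, and let $m_i$ be the least size of an orbit of $X_i$ lying over $O$. Then $m_i/|O|$ divides $a$. If the $m_i$ are unbounded then $a=0$. If they have a maximum $m$, then by compactness $X$ has an orbit of size $m$ over $O$, whose sum maps to $m/|O|$ times the sum of $O$. Hence $\mu$ has the same image in $R[X_0]$ as a linear combination of finite orbit sums.
\end{proof}

We deduce a form of Coleman's Lemma \cite{Coleman}.

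\begin{corol}\label{cor Coleman}
Let $P\leqslant N\trianglelefteq G$ and let $\gamma\in G/N$. If a normalized unit $u\in R\db{\gamma}$ normalizes $P$, then $g^{-1}u$ centralizes $P$ for some $g\in\gamma$.
\end{corol}

\begin{proof}
Let $y\in P$ act on $\gamma$ by $x\mapsto(uyu^{-1})xy^{-1}$. The element $u$ of $R\db{\gamma}$ is fixed and $\varepsilon(u)\notin pR$, so by Lemma \ref{lem orbit sums} the action has a fixed point $g$.
\end{proof}

\subsection{Derivations}

Derivations are always continuous and linear over the coefficient ring. Let $G$ act on $\Lambda$ by conjugation. The formula $d(g)=\delta(g)g^{-1}$ identifies derivations $\delta$ of $\Lambda$ with cocycles $d:G\to\Lambda$, and the inner derivations $\ad(b)$ with the coboundaries. A derivation is determined by its values on a finite generating set, so the derivations form a pseudocompact module.

Let $Y\subseteq G$ be open, closed and stable under conjugation, and let $d:G\to R\db{Y}$ be a cocycle. Suppose that $V\trianglelefteq G$ is open with $YV=Y$, and that $y\in Y/V$ has stabilizer $C_y$ in $G$. For $x\in C_y$, denote by $\psi_y(x)$ the coefficient of $y$ in the image of $d(x)$ in $R[Y/V]$. Then $\psi_y:C_y\to R$ is a homomorphism.

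\begin{lemma}\label{lem coboundary}
Let $P\leqslant G$. If $\psi_y$ vanishes on $P\cap C_y$ for all sufficiently small $V$ and all $y\in Y/V$, then the restriction of $d$ to $P$ is the coboundary of an element of $R\db{Y}$.
\end{lemma}

\begin{proof}
By Shapiro's Lemma this holds in each $R[Y/V]$. Now use linear compactness.
\end{proof}

Let $\zeta$ be a primitive $p$th root of unity, and put $\pi=\zeta-1$, $\mathcal{O}=R[\zeta]$ and $\Lambda_{\mathcal{O}}=\mathcal{O}\otimes_R\Lambda$. We write $\ol{\Lambda}$ for $k\db{G}=\Lambda/p\Lambda=\Lambda_{\mathcal{O}}/\pi\Lambda_{\mathcal{O}}$. The passage from automorphisms close to the identity to derivations is standard (cf.\ \cite{Linckelmann}); what matters for us is that modulo $\pi^2$ is close enough.

\begin{lemma}\label{lem log}
Let $\kappa=1+t\eta$ be an $\mathcal{O}$-algebra automorphism of $\Lambda_{\mathcal{O}}$, where $0\neq t\in\pi^2\mathcal{O}$ and $\eta$ is a linear operator on $\Lambda_{\mathcal{O}}$. Then there is a derivation $\delta$ of $\Lambda$ inducing the same operator as $\eta$ on $\ol{\Lambda}$. It kills every element of $\Lambda$ fixed by $\kappa$, and it preserves $R\db{X}$ whenever $X\subseteq G$ is closed and $\kappa$ preserves $\mathcal{O}\db{X}$.
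\end{lemma}

\begin{proof}
For $j\geqslant2$, the $\pi$-adic valuation of $t^{j-1}/j$ is at least $2(j-1)-(p-1)v_p(j)\geqslant j-1$. So $t^{-1}\log\kappa$ converges to an operator on $\Lambda_{\mathcal{O}}$ congruent to $\eta$ modulo $\pi$. It is a derivation, because $\log\kappa=\lim p^{-n}(\kappa^{p^n}-1)$. Write its restriction to $\Lambda$ as $\sum_{i=0}^{p-2}\pi^i\delta_i$ with $\delta_i:\Lambda\to\Lambda$, and take $\delta=\delta_0$.
\end{proof}

\subsection{Groups of class two}\label{subsection class two}

Let $p$ be odd and let $N$ be a pro-$p$ group of class at most two. Following Baer \cite{Baer}, we regard $N$ as a Lie ring $L(N)$, whose bracket is the group commutator and whose addition is determined by
\begin{equation}\label{eq Baer}
xy=x+y+\tfrac12[x,y].
\end{equation}
The same formula makes any Lie $R$-algebra of class at most two into a group. Denote by $J(N)$ the closed span of $I(N)^3$ and the squares of the elements of $I(N)$. It is an ideal of $R\db{N}$, and it contains the product of any two commuting elements of $I(N)$. The next lemma is a variant of familiar facts about the cube of the augmentation ideal (cf.\ \cite{PS}).

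\begin{lemma}\label{lem Baer}
The map $n\mapsto n-1$ induces an isomorphism of Lie algebras $L(N)_R\iso I(N)/J(N)$, which identifies the group $L(N)_R$ with the multiplicative group $1+I(N)/J(N)$.
\end{lemma}

\begin{proof}
Make $R\oplus L(N)_R$ an associative algebra by setting $x\cdot y=\frac12[x,y]$ on $L(N)_R$. By \eqref{eq Baer}, the map $n\mapsto1+n$ extends to an algebra homomorphism from $R\db{N}$, and this kills $J(N)$. In the other direction, for $n,n'\in N$ we have $[n,n']-1\equiv2(n-1)(n'-1)$ modulo $J(N)$. Hence $n\mapsto n-1$ is additive on $L(N)$, and its linear extension is inverse to the first map.
\end{proof}

\section{The support of the derivations}

\begin{defn}
A normal subgroup $N$ of $G$ \emph{supports the derivations} if, for every open and closed conjugation stable subset $Y$ of $G$ disjoint from $N$, every cocycle $G\to R\db{Y}$ is a coboundary.
\end{defn}

\begin{lemma}\label{lem FAb support}
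If $G$ is FAb then the trivial subgroup supports the derivations.
\end{lemma}

\begin{proof}
All the homomorphisms $\psi_y$ of Lemma \ref{lem coboundary} are zero.
\end{proof}

\begin{prop}\label{prop support}
If $G$ has finite virtual first Betti number, then it has a normal subgroup $N$ such that
\begin{itemize}
\item $N$ supports the derivations,
\item $\rho(N')$ is finite for every absolutely irreducible finite dimensional representation $\rho$ of $N$ over a finite extension of $R[1/p]$.
\end{itemize}
\end{prop}

\begin{proof}
Choose an open normal subgroup $U_0$ for which $\Hom(U_0,\Q_p)$ has the greatest possible dimension, and let $A=U_0/K_0$ be its largest torsion-free abelian quotient, written additively. By maximality, a homomorphism from an open subgroup $C$ of $G$ to $R$ agrees on $C\cap U_0$ with a unique element of $\Hom(A,R[1/p])$. Put $U=C_G(A)$ and $K=U'K_0$. The centre of $U/K_0$ is open, so $K/K_0$ is finite by Schur's Theorem. Hence every homomorphism $C\to R$ vanishes on $C\cap K$. The set
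$$\Delta=\{g\in U\mid C_K(g)\text{ is open in }K\}$$
is an abstract normal subgroup of $G$. Let $N$ be its closure.

Let $d:G\to R\db{Y}$ be a cocycle, with $Y$ as in the definition. We may treat $Y\cap U$ and $Y\setminus U$ separately. Suppose first that $Y\subseteq U$. By Lemma \ref{lem coboundary} we can subtract a coboundary and assume that $d$ vanishes on $K$. It then takes values in $R\db{Y}^K$, which is zero by Lemma \ref{lem orbit sums} because $Y\cap\Delta=\emptyset$.

Suppose now that $Y\cap U=\emptyset$. We show that $\psi_y=0$ for $V\leqslant U_0$ and $y\in Y/V$. The elements of the coset $y$ all induce the same automorphism $g\neq1$ of $A$, and it has finite order. Write $A_V$ for the image of $V$ in $A$. Then $A^-=(g-1)A_V$ is non-zero and $g-1$ is injective on it. Let $V_1\leqslant V$ be open and normal in $G$. In $\Hom(A,R[1/p])$ we have $\psi_y=\sum\psi_{y_1}$, where $y_1$ runs through the elements of $Y/V_1$ over $y$. The cocycle identity gives $\psi_{xy_1x^{-1}}(xvx^{-1})=\psi_{y_1}(v)$ for $x\in G$ and $v\in V_1$. Thus $\psi_{y_1}$ vanishes on $A^-$ and depends only on the $V$-orbit of $y_1$.

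Let $A_1$ be the image of $V\cap C_{y_1}$ in $A$. Then $\psi_{y_1}$ maps $A_1+A^-$ into $R$, and the length of the $V$-orbit of $y_1$ is a multiple of
$$|A_V:A_1|=|A_V:A_1+A^-|\cdot|A^-:A^-\cap A_1|.$$
So the contribution of this orbit to $\psi_y$ maps $A_V$ into $|A^-:A^-\cap A_1|\,R$. But $(g-1)A_1\subseteq A_{V_1}$, so this index is a multiple of the index of $\{a\in A^-\mid(g-1)a\in A_{V_1}\}$ in $A^-$. The latter does not depend on $y_1$ and tends to infinity as $V_1$ shrinks. Hence $\psi_y=0$, and $d$ is a coboundary by Lemma \ref{lem coboundary}.

Finally, let $\rho$ be as in the statement. Since $\Delta$ is dense in $N$, finitely many elements of $\rho(\Delta)$ span the full matrix algebra. As $N'\leqslant K$, an open subgroup of $N'$ centralizes them, and so acts by scalar matrices. These have determinant $1$, so there are finitely many of them.
\end{proof}

\section{Refining a grading}\label{section gradings}

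We fix some notation for the next two lemmas. Let $N_1<N$ be open normal subgroups of $G$ with $|N:N_1|=p$, and let $H$ be an $N$-homogeneous group basis. Put $\Gamma=G/N$, let $M$ be the kernel of $\deg:H\to\Gamma$ and put $B=R\db{N}=R\db{M}$ and $\ol{B}=B/pB$. The algebra $\Lambda$ is graded by $\Gamma$, and an operator is \emph{graded} if it preserves each component.

Choose a homomorphism $\chi:N\to\F_p$ with kernel $N_1$; it is $G$-invariant. Extend it to a function $c:G\to\F_p$ satisfying $c(gn)=c(g)+\chi(n)$ for $g\in G$, $n\in N$. Then $c(gg')-c(g)-c(g')$ is a function $e(\gamma,\gamma')$ of the cosets $\gamma=gN$ and $\gamma'=g'N$, which vanishes if either coset is trivial. Define graded operators $\tau$ on $\Lambda_{\mathcal{O}}$ and $D$ on $\ol{\Lambda}$ by
$$\tau(g)=\zeta^{c(g)}g,\qquad D(g)=c(g)g\qquad(g\in G).$$
Thus $D^p=D$, and $D$ is the reduction of $(\tau-1)/\pi$. For $x,y$ of degrees $\gamma,\gamma'$ we have
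\begin{equation}\label{eq Leibniz}
\tau(xy)=\zeta^{e(\gamma,\gamma')}\tau(x)\tau(y),\qquad D(xy)=D(x)y+xD(y)+e(\gamma,\gamma')xy.
\end{equation}
We call $e$ the \emph{multiplier} of $\tau$ and of $D$. Multipliers add when graded operators satisfying a rule of the first kind are composed.

The cocycle of a graded derivation $\delta$ takes values in $B=\bigoplus_{j\in\F_p}R\db{\chi^{-1}(j)}$. This is a decomposition of $G$-modules, so it gives a decomposition $\delta=\sum_j\delta_j$ into derivations. The derivation $\delta_j$ raises the value of $c$ by $j$, so that $[D,\delta_j]=j\delta_j$ on $\ol{\Lambda}$.

\begin{lemma}\label{lem one step}
Suppose that $H$ is $N_1$-homogeneous modulo $p^n$, where $n\geqslant1$. There is a derivation $\delta$ of $\Lambda$, vanishing on $H\cap N_1$ and with cocycle taking values in $R\db{N\setminus N_1}$, such that $h+p^n\delta(h)\in R\db{gN_1}+p^{n+1}\Lambda$ for every $h\in H$ of degree $gN_1$.
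\end{lemma}

\begin{proof}
Define $\sigma(h)=\zeta^{c(g)}h$ for $h\in H$ of degree $gN_1$. This gives a graded operator with multiplier $e$, so $\kappa=\tau\sigma^{-1}$ is a graded algebra automorphism. It fixes $H\cap N_1$. Write $h=h_0+p^n\sum_{j=1}^{p-1}h_j$, where $h_j$ is supported on the coset of $N_1$ in $gN$ on which $c=c(g)+j$. Then
$$\kappa(h)=h+p^n\sum_{j=1}^{p-1}(\zeta^j-1)h_j.$$
Since $H$ spans a dense submodule, Lemma \ref{lem log} applies with $t=\pi p^n$. It gives a graded derivation $\delta'$ that vanishes on $H\cap N_1$ and satisfies $\delta'(h)\equiv\sum jh_j$ modulo $p$. Comparing components, $\delta'_j(h)\equiv jh_j$. Take $\delta=-\sum_{j=1}^{p-1}j^{-1}\delta'_j$.
\end{proof}

The next lemma is the heart of the paper. Its middle part says, in effect, that the characters of $H$ form a maximal torus of derivations, a point of view found in \cite{BR}.

\begin{lemma}\label{lem key}
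Suppose that every cocycle $G\to R\db{N\setminus N_1}$ is a coboundary. Then $uHu^{-1}$ is $N_1$-homogeneous for some normalized unit $u$ of $B$.
\end{lemma}

\begin{proof}
For each $H$-invariant homomorphism $\lambda:M\to\F_p$, construct operators $\tau_\lambda$ and $D_\lambda$ from $(H,M,\lambda)$ in the way that $\tau$ and $D$ were constructed from $(G,N,\chi)$. They are graded, by Lemma \ref{lem degree}. The commutator $\kappa=\tau_\lambda\tau\tau_\lambda^{-1}\tau^{-1}$ has multiplier zero, so it is an algebra automorphism. It has the form $1+\pi^2\eta$, where $\eta$ reduces to $[D_\lambda,D]$. By Lemma \ref{lem log}, $[D_\lambda,D]$ is the reduction of a graded derivation $\delta$ of $\Lambda$. The component $\delta_0$ reduces to zero, because $[D_\lambda,D]$ lies in the image of the diagonalizable map $[D,-]$. The other components are inner by hypothesis. Therefore
\begin{equation}\label{eq inner}
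[D_\lambda,D]\in\ad(\ol{B})\quad\text{for all }\lambda.
\end{equation}

\medskip

We next show that $D$ differs by an element of $\ad(\ol{B})$ from an operator that is diagonal on $H$. The finitely many maps $[D_\lambda,-]$ commute, are diagonalizable and preserve $\ad(\ol{B})$. Decompose $D$ into joint eigenvectors for them. By \eqref{eq inner}, those with a non-zero eigenvalue lie in $\ad(\ol{B})$. So $D\in D_0+\ad(\ol{B})$, where $D_0$ is graded, has multiplier $e$ and commutes with every $D_\lambda$. In particular $D_0$ preserves each $k\db{hM_1}$, where $M_1=M^p[M,H]$.

Put $c'(h)=\varepsilon(D_0h)\in k$. By \eqref{eq Leibniz}, $c'(hh')=c'(h)+c'(h')+e(\deg h,\deg h')$. Hence $c'$ restricts to an $H$-invariant homomorphism on $M$ and is constant on the cosets of the open subgroup $M_1$. Its values thus lie in a finite field $\F_q$. The operator $D'$ given by $D'(h)=c'(h)h$ has multiplier $e$, commutes with $D_0$ and satisfies $D'^q=D'$. So $\nu=D_0-D'$ is a derivation. Its image lies in the ideal generated by $I(M_1)$, hence in the square of the maximal ideal of $\ol{\Lambda}$, because $M_1\leqslant\Phi(H)$. It follows that the powers of $\nu$ tend to zero. Now $\ad(\ol{B})$ is a restricted Lie algebra normalized by $D_0$, so Jacobson's formula for the $p$th power of a sum \cite[\S V.7]{Jacobson} gives
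$$D=D^{q^n}\equiv D_0^{q^n}=D'+\nu^{q^n}\pmod{\ad(\ol{B})}$$
for all $n$. As $\ad(\ol{B})$ is closed, we conclude that $D'=D+\ad(b)$ for some $b\in\ol{B}$.

\medskip

Consider the graded operator $\nabla(x)=D(x)+bx$ on $\ol{\Lambda}$. For $x,y$ of degrees $\gamma,\gamma'$, we find from \eqref{eq Leibniz} that
\begin{equation}\label{eq nabla}
\nabla(xy)-e(\gamma,\gamma')xy=D'(x)y+x\nabla(y)=\nabla(x)y+xD(y).
\end{equation}
So on each component, moving $\nabla$ past left multiplication by an element of $H$, or past right multiplication by an element of $G$, adds to it a scalar in $\F_q$. Thus $\nabla^q-\nabla$ is an endomorphism of the bimodule $\ol{\Lambda}$; that is, it is multiplication by an element $z\in\ol{B}$ central in $\ol{\Lambda}$. Since $k$ is algebraically closed, Hensel's Lemma gives a solution of $w^q-w=z$ in the closed subalgebra generated by $z$. Multiplication by $w$ commutes with $\nabla$, and $\ad(w)=0$. Replacing $b$ by $b-w$, we may suppose that $\nabla^q=\nabla$.

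Now $1$ is a sum of eigenvectors of $\nabla$ in $\ol{B}$, and one of them, say $v$, is a unit. Let $\nabla(v)=\mu v$. For $h\in H$ put $x=v^{-1}hv$. Applying \eqref{eq nabla} to both sides of $hv=vx$ gives $(c'(h)+\mu)vx=\mu vx+vD(x)$. So $x$ is an eigenvector of $D$ lying in a single $\Gamma$-component, which means that it is supported on one coset of $N_1$. After conjugating by a lift of $v$, the basis $H$ is $N_1$-homogeneous modulo $p$.

Suppose that it is so modulo $p^n$. The derivation of Lemma \ref{lem one step} is $\ad(b_n)$ for some $b_n\in B$, by hypothesis, and conjugation by $1+p^nb_n$ makes $H$ homogeneous modulo $p^{n+1}$. The product of all these units converges, and a scalar multiple of it is the required $u$.
\end{proof}

When $p$ is odd, the last step of this proof can be carried out without any hypothesis on derivations.

\begin{prop}\label{prop lift}
Let $p$ be odd, let $N$ be any normal subgroup of $G$ and let $H$ be a group basis that is $N$-homogeneous modulo $p$. There is an automorphism $\beta$ of $\Lambda$ such that $\beta(H)$ is $N$-homogeneous. It can be chosen to preserve $\varepsilon$, to fix $C=H\cap N$ pointwise and to be congruent to the identity modulo $p$.
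\end{prop}

\begin{proof}
Let $\mathcal{A}_n$ be the group of automorphisms that preserve $\varepsilon$, fix $C$ pointwise and are congruent to the identity modulo $p^n$. Given a derivation $\delta$ vanishing on $C$, define a derivation $\delta^0$ by $\delta^0(g)=\varepsilon(\delta g)g$ for $g\in G$. Since $p$ is odd, $\exp(p^n(\delta-\delta^0))$ lies in $\mathcal{A}_n$ and is congruent to $1+p^n(\delta-\delta^0)$ modulo $p^{n+1}$. The term $\delta^0$ preserves supports, so it has no effect on homogeneity modulo $p^{n+1}$.

Suppose first that $V$ is an open normal subgroup containing $N$ and that $H$ is $V$-homogeneous modulo $p^n$. We claim that some element of $\mathcal{A}_n$ makes $H$ $V$-homogeneous. If $V\neq G$, choose $V^+\trianglelefteq G$ containing $V$ with index $p$. By induction on the index we may suppose that $H$ is $V^+$-homogeneous. Exponentiating the derivation of Lemma \ref{lem one step} as above preserves this property and makes $H$ $V$-homogeneous modulo $p^{n+1}$. Iterating and passing to the limit proves the claim.

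Now suppose that $H$ is $N$-homogeneous modulo $p^n$. For $V$ as above, consider the derivations $\delta$ vanishing on $C$ for which every $h+p^n\delta(h)$ is supported on a single coset of $V$ modulo $p^{n+1}$. They form a coset of a closed submodule, which is non-empty by the claim and Lemma \ref{lem log}. By linear compactness one $\delta$ serves for all $V$, and it gives an element of $\mathcal{A}_n$ making $H$ $N$-homogeneous modulo $p^{n+1}$. Once more we iterate and pass to the limit.
\end{proof}

\section{The theorem of Roggenkamp and Scott}

\begin{theorem}\label{thm homogeneous}
Let $p$ be any prime and suppose that $N\trianglelefteq G$ supports the derivations. Then every group basis of $\Lambda$ is conjugate by a normalized unit to an $N$-homogeneous one.
\end{theorem}

\begin{proof}
Choose open normal subgroups $G=N_0>N_1>\cdots$ with successive indices $p$ and with intersection $N$. Lemma \ref{lem key} gives, one after another, normalized units $u_i\in R\db{N_i}$ such that the conjugate of $H$ by $u_i\cdots u_0$ is $N_{i+1}$-homogeneous. If the chain is finite there is nothing more to do.

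Otherwise we make the product converge, using the freedom to multiply $u_i$ on the left by a normalized unit of $R\db{N_{i+1}}$ before choosing $u_{i+1}$. Let $G=V_0\geqslant V_1\geqslant\cdots$ be open normal subgroups with trivial intersection, and let $j(i)$ be the largest $j\leqslant i$ such that $N_iV_j=N_{i+1}V_j$. Then $j(i)$ tends to infinity. The algebras $R\db{N_i}$ and $R\db{N_{i+1}}$ have the same image in $R[G/V_{j(i)}]$, so we can arrange that $u_i$ has image $1$ there. The products $u_i\cdots u_0$ now converge to a unit $u$. The basis $uHu^{-1}$ is $N_i$-homogeneous for every $i$, hence $N$-homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm FAb}]
Regard $H$ as a group basis of $\Lambda$ contained in $\Z_p\db{G}$. By Lemma \ref{lem FAb support}, Theorem \ref{thm homogeneous} and Lemma \ref{lem degree}, there are a normalized unit $u\in\Lambda$ and an isomorphism $\varphi:H\to G$ such that $uh=\varphi(h)u$ for all $h\in H$. The retraction $r:\Lambda\to\Z_p\db{G}$ is a homomorphism of $\Z_p\db{G}$-bimodules, so $r(u)$ satisfies the same equations. It has augmentation $1$ and hence is a unit.
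\end{proof}

\section{Change of coefficients}

From now on $p$ is odd. In the proof above, the return from $R$ to $\Z_p$ was a linear problem. For Theorem \ref{main} we have to compare two extensions whose kernels have class two, and the equations become quadratic. In this section we reduce them to linear ones. The corresponding argument for abelian kernels is in the spirit of Whitcomb \cite{Whitcomb}.

\begin{theorem}\label{thm descent}
Let $\cU$ be an abstract group containing finitely generated pro-$p$ groups $G$ and $H$, and having a normal subgroup $\cN$ with $\cU=\cN G=\cN H$. Suppose that
\begin{enumerate}
\item $\cN$ is the group of a pseudocompact Lie $R$-algebra of class at most two, on which $\cU$ acts by continuous $R$-linear maps;
\item $N=G\cap\cN$ and $M=H\cap\cN$ are closed in $G$ and $H$, and the inclusions induce isomorphisms $L(N)_R\iso\cN\iso L(M)_R$;
\item there is a subgroup $Z\leqslant N\cap M$, closed and normal in both $G$ and $H$, that is central in $N$ and $M$ and contains $N'$ and $M'$;
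\item the natural map $G\to k\otimes G/\Phi(G)$ extends to a homomorphism on $\cU$ that is continuous and $R$-linear on $\cN$ and maps $H$ into $G/\Phi(G)$.
\end{enumerate}
Then $G\iso H$.
\end{theorem}

\begin{proof}
Put $\Gamma=\cU/\cN=G/N=H/M$ and consider the $\Gamma$-modules
$$Q_G=N/Z,\qquad Q_H=M/Z,\qquad\cQ=\cN/Z_R=(Q_G)_R=(Q_H)_R.$$
The bracket gives an alternating $R$-bilinear map $\omega:\cQ\times\cQ\to Z_R$. Denote by $r_G$ and $r_H$ the retractions of $\cN$ onto $N$ and $M$, and also the induced retractions of $\cQ$. They agree on $Z_R$.

\medskip

\noindent\emph{Step 1: the two $\Z_p$-structures on $\cQ$ are close.} Let $\cV$ be the quotient of $\cQ$ by the closure of $p\cQ+\sum_{\gamma}(\gamma-1)\cQ$, and let $V_G,V_H$ be the images of $Q_G,Q_H$, so that $\cV=(V_G)_R=(V_H)_R$. Let $\widetilde{G}$ and $\widetilde{H}$ be the images of $G$ and $H$ modulo the kernel of $\cN\to\cV$. They have the same product with $\cV$, which is central of exponent $p$. Hence they have the same $p$th powers and the same commutators, and so $\Phi(\widetilde{G})=\Phi(\widetilde{H})$ by \cite[Cor.\ 1.20]{DDMS}. Thus $V_0=\cV\cap\Phi(\widetilde{G})$ lies in both $V_G$ and $V_H$. Put $\cV_0=(V_0)_R$. The finite dimensional space $\cV/\cV_0$ embeds in $k\otimes\widetilde{G}/\Phi(\widetilde{G})$, and hypothesis 4 shows that its $\F_p$-form $V_H/V_0$ is contained in, hence equal to, its $\F_p$-form $V_G/V_0$.

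Let $\jj$ be the set of continuous $R\Gamma$-endomorphisms of $\cQ$ that induce zero on both $\cV_0$ and $\cV/\cV_0$. It is a non-unital $R$-algebra. A product of $2n$ of its elements maps $\cQ$ into the $n$th term of its radical series, so power series in an element of $\jj$ converge. In particular, if $t\in\jj$ preserves $Q_G$ or $Q_H$, then $1+t$ is bijective on that subgroup. Also, if $t\in\jj$ then the $R$-linear extension of $r_Ht|_{Q_H}$ lies in $\jj$, because $r_H$ preserves $\cV_0$.

\medskip

\noindent\emph{Step 2: there is $a\in1+\jj$ that preserves $\omega$ and maps $Q_H$ onto $Q_G$.} We use the classical square root argument for pencils of forms (cf.\ \cite[Ch.\ XII]{Gantmacher}). Let $f$ and $f'$ be the $R$-linear extensions to $\cQ$ of $r_G|_{Q_H}$ and $r_H|_{Q_G}$. By Step 1 they lie in $1+\jj$. For $x\in Q_H$ and $y\in Q_G$, naturality of the retractions gives
$$\omega(fx,y)=r_G\,\omega(x,y)=r_H\,\omega(x,y)=\omega(x,f'y),$$
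and the outer equality extends to all $x,y\in\cQ$. So $s=f'f$ satisfies $\omega(sx,y)=\omega(fx,fy)=\omega(x,sy)$. The binomial series for $s^{-1/2}$ has coefficients in $\Z_p$, so $s^{-1/2}$ is self-adjoint and is bijective on $Q_H$. Put $a=fs^{-1/2}$. It preserves $\omega$, and $aQ_H=fQ_H=Q_G$ because $ff'$ is bijective on $Q_G$.

\medskip

\noindent\emph{Step 3: construction of the isomorphism.} Write $\Delta X$ for the diagonal copy of a subgroup $X$ in the fibre product $\cU\times_\Gamma\cU$, and write $\ol{x}$ for the image in $\cQ$ of $x\in\cN$. Put
$$\cE=(\cU\times_\Gamma\cU)/\Delta Z_R,\qquad\cL=\{(x,y)\in\cN\times\cN\mid\ol{y}=-a\ol{x}\}/\Delta Z_R.$$
The subgroup $\cL$ is normal in $\cE$ because $a$ is equivariant, and abelian because $a$ preserves $\omega$. Since $1+a$ is invertible, $\Delta\cU/\Delta Z_R$ is a complement to $\cL$. Projection along this complement is a crossed homomorphism $d:\cE\to\cL$ that is the identity on $\cL$. For $x,y\in\cN$, the first coordinate of $d(x,y)$ has image $(1+a)^{-1}(\ol{x}-\ol{y})$ in $\cQ$.

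Let $E=(H\times_\Gamma G)/\Delta Z\leqslant\cE$ and $L=E\cap\cL$. As $aQ_H=Q_G$, we have $\cL=L_R$. The retraction $r:\cL\to L$ is $E$-equivariant and is induced by $(r_H,r_G)$. Hence $rd:E\to L$ is a crossed homomorphism that is the identity on $L$, and its kernel is a complement to $L$ in $E$. Let $S$ be the preimage of this kernel in $H\times_\Gamma G$.

The group $S$ maps onto $\Gamma$. Since $L$ contains $(Z\times Z)/\Delta Z$, we have $S\cap(Z\times Z)=\Delta Z$, and the image of $S\cap(M\times N)$ in $Q_H\times Q_G$ consists of the pairs $(x,ax')$ with $x,x'\in Q_H$ and
$$r_H(1+a)^{-1}x=r_H(1+a)^{-1}ax'.$$
Both $(1+a)^{-1}$ and $(1+a)^{-1}a$ lie in $\frac12+\jj$, so by Step 1 both sides define bijections of $Q_H$. This image is therefore the graph of an isomorphism $Q_H\to Q_G$. It follows that the projections $S\to H$ and $S\to G$ are bijective. An abstract isomorphism of finitely generated pro-$p$ groups is continuous \cite[Cor.\ 1.21]{DDMS}.
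\end{proof}

\section{The isomorphism problem}

In this section we prove Theorem \ref{main}. Theorem \ref{thm homogeneous} takes us as far as the subgroup $N$ of Proposition \ref{prop support}, and the next two lemmas will take us from there to a subgroup of class two.

\begin{lemma}\label{lem derived}
Let $N$ be as in Proposition \ref{prop support} and let $H$ be an $N$-homogeneous group basis. After conjugating $H$ by a unit of $R\db{N}$, the group $N'$ is a normal subgroup of $H$.
\end{lemma}

\begin{proof}
Write $B=R\db{N}=R\db{M}$ as in Lemma \ref{lem degree}. An absolutely irreducible representation of a finite quotient $M/V$ is an absolutely irreducible representation of $B$, hence of $N$. Finitely many of these are together faithful on $R[M/V]$, so $N'$ has finite image in $R[M/V]$. By Corollary \ref{cor Weiss} we may suppose that $N'\leqslant M$. The closed ideal generated by the ring commutators of $B$ is equal both to $B\,I(N')$ and to $B\,I(M')$. A subgroup $P$ of $M$ is determined by the left ideal $B\,I(P)$, as the stabilizer of the image of $1$ in $B/B\,I(P)=R\db{M/P}$. So $N'=M'$, which is normal in $H$.
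\end{proof}

\begin{lemma}\label{lem class two}
Let $N\trianglelefteq G$ and $P=N'$. Let $W$ be maximal among the abelian subgroups of $P$ that are normal in $G$. Put $\Omega=\{w\in W\mid w^p=1\}$ and $\z=I(\Omega)\Lambda$. There is a normal subgroup $N_0$ of $G$ such that $N_0'\leqslant W\leqslant Z(N_0)$ and
$$R\db{N}^P\subseteq R\db{N_0}+p\Lambda+\z^2.$$
\end{lemma}

\begin{proof}
Let $X$ be the abstract normal subgroup of $G$ consisting of the $x\in C_N(W)$ with $C_P(x)$ open in $P$. We claim that $X\cap P\leqslant W$. An element of $X\cap P$ lies in $Y=C_P(P_1W)$ for some open subgroup $P_1$ of $P$ that is normal in $G$. The normal subgroup $(Y\cap P_1)W$ is abelian, so $Y\cap P_1\leqslant W$ and $YW/W$ is finite. If it were non-trivial, it would contain a non-trivial central element $yW$ of $G/W$, and $\langle y,W\rangle$ would contradict the maximality of $W$. This proves the claim. Hence the closure $N_0$ of $XW$ satisfies $N_0'\leqslant W\leqslant Z(N_0)$.

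By Lemma \ref{lem orbit sums}, it remains to consider the sum of a finite $P$-orbit in $N$. If the orbit centralizes $W$, then it lies in $X$. If not, it is a union of $W$-orbits $W_xx$, where $W_x=\{wxw^{-1}x^{-1}\mid w\in W\}$ is a non-trivial finite subgroup of $W$. The sum of $W_xx$ is a multiple of $1+z+\cdots+z^{p-1}$ for some $z\in\Omega$. This element is congruent to $(z-1)^{p-1}$ modulo $p$, and $p-1\geqslant2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Regard $H$ as a group basis of $\Lambda$ contained in $\Z_p\db{G}$. Then
\begin{equation}\label{eq rational}
\text{the image of $h-1$ in $\m/(\m^2+p\Lambda)=k\otimes G/\Phi(G)$ lies in $G/\Phi(G)$ for all $h\in H$,}
\end{equation}
and this remains true when $H$ is conjugated by a unit of $\Lambda$. Let $N$ be as in Proposition \ref{prop support}. By Theorem \ref{thm homogeneous} and Lemma \ref{lem derived}, we may suppose that $H$ is $N$-homogeneous and that $P=N'$ is a normal subgroup of $H$. Choose $W$, $\Omega$, $\z$ and $N_0$ as in Lemma \ref{lem class two}. By Corollary \ref{cor Coleman}, for each $h\in H$ there is $g\in G$ such that $h\in g\,R\db{N}^P$. Consequently $W$ and $\Omega$ are normal in $H$, and
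\begin{equation}\label{eq nearly}
h\in R\db{gN_0}+p\Lambda+\z^2.
\end{equation}

Thus $H/\Omega$ is a group basis of $\Lambda/\z=R\db{G/\Omega}$ that is $N_0/\Omega$-homogeneous modulo $p$. Let $\beta=1+pb$ be the automorphism of $\Lambda/\z$ given by Proposition \ref{prop lift}. It fixes $W/\Omega$ pointwise. By Lemma \ref{lem degree}, the map $\deg:h\mapsto gN_0$ is an epimorphism $H\to G/N_0$, and its kernel $M_0$ satisfies $\beta(R\db{M_0/\Omega})=R\db{N_0/\Omega}$. Hence $R\db{M_0/W}\iso R\db{N_0/W}$ is commutative. An element of $M_0$ acts on $W$ as an element of $N_0$ does, that is, trivially. So $M_0'\leqslant W\leqslant Z(M_0)$.

\medskip

We lift $\beta$ to $\Lambda_2=\Lambda/\z^2$. For $z\in\Omega$ we have $p(z-1)\in\z^2$, so multiplication by $p$ induces a map of bimodules $\Lambda/\z\to\Lambda_2$. We can therefore define
$$\beta_2(x)=x+p\,b(x+\z)\qquad(x\in\Lambda_2).$$
The identity $b(xy)=b(x)y+xb(y)+pb(x)b(y)$ shows that $\beta_2$ is multiplicative. It is congruent to the identity modulo $p$, hence is an automorphism. It lifts $\beta$, preserves $\varepsilon$ and fixes $W$ pointwise.

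Let $V$ be an open normal subgroup of $G$ containing $N_0$. The ideals $\z$ and $\z^2$ are homogeneous for the grading of $\Lambda$ by the modules $R\db{\gamma}$, $\gamma\in G/V$, and also for the grading by the modules $R\db{H_\gamma}$, where $H_\gamma$ is the set of elements of $H$ whose degree lies in $\gamma$. Let $h\in H_\gamma$. In the first grading, the components of $\beta_2(h)$ outside $\gamma$ vanish modulo $\z$ by the choice of $\beta$, and modulo $p$ by \eqref{eq nearly}. Since $\Lambda/\z$ is torsion-free, $\z\cap p\Lambda=p\z\subseteq\z^2$, so these components are zero. Thus $\beta_2$ maps the image of each $R\db{H_\gamma}$ into the image of $R\db{\gamma}$, and being bijective it maps it onto. Intersecting over $V$ and using linear compactness, we see that $\beta_2$ maps the image of $R\db{M_0}$ onto the image $B_2$ of $R\db{N_0}$, and that $\beta_2(h)\in gB_2$ when $\deg h=gN_0$.

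\medskip

A continuous section of the cosets of $N_0$ shows that $R\db{N_0}$ is a direct summand of $\Lambda$ as a left $R\db{N_0}$-module. So the kernel of $R\db{N_0}\to B_2$ is $I(\Omega)^2R\db{N_0}$, which lies in the ideal $J(N_0)$ of \S\ref{subsection class two}. The same holds for $M_0$. Let $I$ be the augmentation ideal of $B_2$ and let $J$ be the closed span of $I^3$ and the squares in $I$. By Lemma \ref{lem Baer}, the Lie algebra $I/J$ is identified with $L(N_0)_R$, and by means of $\beta_2$ with $L(M_0)_R$. Working with units of $\Lambda_2$, define
$$\cU=G(1+I)/(1+J),\qquad\cN=(1+I)/(1+J).$$
Map $G$ to $\cU$ in the natural way, and map $H$ to $\cU$ by $\beta_2$. The composites with $\cU\to\cU/\cN=G/N_0$ are onto, with kernels $N_0$ and $M_0$, and these kernels embed in $\cN$. So $G$ and $H$ embed in $\cU$, and hypotheses 1 and 2 of Theorem \ref{thm descent} hold. Hypothesis 3 holds with $Z=W$, because $\beta_2$ fixes $W$. Hypothesis 4 holds for the homomorphism $u\mapsto u-1$ from $\cU$ to $\m/(\m^2+p\Lambda)$, by \eqref{eq rational} and because $\beta_2$ is the identity modulo $p$. Hence $G\iso H$.

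For the last assertion of the theorem, recall that a $p$-adic analytic pro-$p$ group has finite rank \cite[Cor.\ 8.34]{DDMS}, and the rank bounds the first Betti number of every open subgroup.
\end{proof}

\begin{corol}\label{cor abstract}
Let $\Gamma_1$ be a finitely generated abstract group such that the ranks of the abelianizations of its subgroups of finite index are bounded, and let $\Gamma_2$ be a group with $\Z\Gamma_2\iso\Z\Gamma_1$. Then $\Gamma_1$ and $\Gamma_2$ have isomorphic pro-$p$ completions for every odd prime $p$. If these abelianizations are all finite, then the same holds for $p=2$.
\end{corol}

\begin{proof}
The ring $\Z\Gamma_2$ is finitely generated, hence so is the group $\Gamma_2$. We may suppose that the isomorphism preserves the augmentation. Completing at the kernel of the augmentation to $\F_p$ gives an isomorphism between the completed group algebras of the two pro-$p$ completions, to which Theorem \ref{main} or Theorem \ref{thm FAb} applies.
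\end{proof}

\begin{thebibliography}{99}

\bibitem{Ardakov} K.~Ardakov, The centre of completed group algebras of pro-$p$ groups, \emph{Doc. Math.} 9 (2004), 599--606.

\bibitem{AB} K.~Ardakov and K.~A.~Brown, Ring-theoretic properties of Iwasawa algebras: a survey, \emph{Doc. Math.}, Extra Volume Coates (2006), 7--33.

\bibitem{Baer} R.~Baer, Groups with abelian central quotient group, \emph{Trans. Amer. Math. Soc.} 44 (1938), 357--386.

\bibitem{BR} B.~Briggs and L.~Rubio y Degrassi, Maximal tori in $\mathrm{HH}^1$ and the fundamental group, \emph{Int. Math. Res. Not.} (2023).

\bibitem{Brumer} A.~Brumer, Pseudocompact algebras, profinite groups and class formations, \emph{J. Algebra} 4 (1966), 442--470.

\bibitem{Coleman} D.~B.~Coleman, On the modular group ring of a $p$-group, \emph{Proc. Amer. Math. Soc.} 15 (1964), 511--514.

\bibitem{DDMS} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

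\bibitem{Gabriel} P.~Gabriel, Des cat\'egories ab\'eliennes, \emph{Bull. Soc. Math. France} 90 (1962), 323--448.

\bibitem{Gantmacher} F.~R.~Gantmacher, \emph{The theory of matrices}, vol.~2, Chelsea, 1959.

\bibitem{GMR} D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, Non-isomorphic $2$-groups with isomorphic modular group algebras, \emph{J. Reine Angew. Math.} 783 (2022), 269--274.

\bibitem{Hertweck} M.~Hertweck, A counterexample to the isomorphism problem for integral group rings, \emph{Ann. of Math.} 154 (2001), 115--138.

\bibitem{Jacobson} N.~Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{Linckelmann} M.~Linckelmann, Integrable derivations and stable equivalences of Morita type, \emph{Proc. Edinb. Math. Soc.} 61 (2018), 343--362.

\bibitem{MS} J.~W.~MacQuarrie and P.~Symonds, Blocks of profinite group algebras and the extended Brauer correspondence, arXiv:2611.29667.

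\bibitem{MSZ} J.~W.~MacQuarrie, P.~Symonds and P.~A.~Zalesskii, Infinitely generated pseudocompact modules for finite groups and Weiss' Theorem, \emph{Adv. Math.} 361 (2020), 106925.

\bibitem{PS} I.~B.~S.~Passi and S.~K.~Sehgal, Isomorphism of modular group algebras, \emph{Math. Z.} 129 (1972), 65--73.

\bibitem{Rog} K.~W.~Roggenkamp, Subgroup rigidity of $p$-adic group rings (Weiss arguments revisited), \emph{J. London Math. Soc.} 46 (1992), 432--448.

\bibitem{RS} K.~W.~Roggenkamp and L.~L.~Scott, Isomorphisms of $p$-adic group rings, \emph{Ann. of Math.} 126 (1987), 593--647.

\bibitem{Weiss} A.~Weiss, Rigidity of $p$-adic $p$-torsion, \emph{Ann. of Math.} 127 (1988), 317--332.

\bibitem{Whitcomb} A.~Whitcomb, \emph{The group ring problem}, Ph.D. thesis, University of Chicago, 1968.

\end{thebibliography}

\end{document}
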